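\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[No Mass Drop for Generic Mean Curvature Flows]{No Mass Drop and Multiplicity One for Generic Mean Curvature Flows in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the level set flow in $\R^n$ with smooth initial data. We show that almost every level set satisfies Brakke's inequality with equality, and that its singular set has parabolic Hausdorff dimension less than $n-1$. Consequently, the Allen-Cahn approximation of such a flow converges with multiplicity one at every time. The neighboring level sets provide a positive solution of the linearized flow. Comparing this solution with two-point barriers, we obtain a space-time bound for the second fundamental form with an exponent larger than two. No assumption on convexity, entropy or dimension is made.
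\end{abstract}

\maketitle

\section{Introduction and Main Results}

A weak mean curvature flow may lose area faster than its curvature accounts for, and a diffuse approximation of it may carry several layers on the same hypersurface. The purpose of this paper is to exclude both phenomena for generic initial data.

Let $n\ge2$ and $g\in C_c^\infty(\R^n)$. Let $w$ be the viscosity solution \cite{CGG,ES1} of
\begin{equation}\label{LS}
 w_t=|\nabla w|\dv\frac{\nabla w}{|\nabla w|},\qquad w(\cdot,0)=g .
\end{equation}
For a level $s>0$, we write
\[
 \Gamma_t=\{w(\cdot,t)=s\},\qquad E_t=\{w(\cdot,t)>s\},\qquad
 \mu_t=\Hm^{n-1}\llcorner\Gamma_t .
\]
The family $\Gamma_t$ is the level set flow of $\Gamma_0$. Every smooth boundary of a bounded open set, together with its nearby parallel hypersurfaces, arises in this way. Brakke's formulation \cite{Brakke} of the flow is the inequality
\begin{equation}\label{BI}
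 \int\varphi\,d\mu_{t}\Big|_{t=t_1}^{t=t_2}
 \le\int_{t_1}^{t_2}\!\!\int\bigl(\varphi_t+\nabla\varphi\cdot\vec H-\varphi|\vec H|^2\bigr)\,d\mu_t\,dt,
 \qquad\varphi\ge0 ,
\end{equation}
where $\vec H$ is the mean curvature vector. Smooth flows satisfy \eqref{BI} with equality. A weak flow may not, and its mass may even drop discontinuously. A long-standing conjecture asserts that equality holds for level set flows that do not fatten; see Payne \cite{Payne} for an account.

Evans and Spruck \cite{ES4} and Ilmanen \cite{Ilm94} showed that almost every level set satisfies \eqref{BI} with unit density, and hence is smooth almost everywhere. Ullrich and Laux \cite{UL} added that it is a $BV$ solution with the sharp dissipation inequality. For mean convex data, White \cite{W00} bounded the dimension of the singular set by $n-2$, and Metzger and Schulze \cite{MS} proved that no mass is lost. Payne \cite{Payne} excluded mass drop for generic flows up to the first planar tangent flow of higher multiplicity. In $\R^3$, a much more precise picture follows from the multiplicity one theorem of Bamler and Kleiner \cite{BK} and the work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCS}. For $n\ge4$, as far as we know, the conjecture was open even for almost every level.

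The same difficulty appears for the Allen-Cahn equation
\begin{equation}\label{AC}
 \partial_tu_\varepsilon=\Delta u_\varepsilon-\varepsilon^{-2}W'(u_\varepsilon),
 \qquad W(u)=\tfrac14(1-u^2)^2 .
\end{equation}
Its solutions converge to $\pm1$ away from the level set flow \cite{ESS}. The energy measures
\[
 \mu^\varepsilon_t=\Bigl(\frac\varepsilon2|\nabla u_\varepsilon|^2+\frac{W(u_\varepsilon)}\varepsilon\Bigr)dx
\]
subconverge to $\sigma_W=\int_{-1}^1\sqrt{2W}$ times a Brakke flow \cite{Ilm93}, which has integer multiplicity \cite{Ton}. Higher multiplicity can occur for layered initial data \cite{BS}. That it does not develop from a single layer is the energy convergence hypothesis, which goes back to Luckhaus and Sturzenhecker \cite{LSt} and is assumed, for instance, in \cite{LSi}.

We fix some terminology. A point $(x,t)$ with $t>0$ and $x\in\Gamma_t$ is \emph{regular} if the sets $\Gamma_t$ form a smooth embedded mean curvature flow in a space-time neighborhood of it. The remaining points of the flow with $t>0$ form the set $\Sing$. On the regular part, $A$ is the second fundamental form. We write $\dim_P$ for Hausdorff dimension in the metric $\max\{|x-x'|,|t-t'|^{1/2}\}$, in which a smooth flow has dimension $n+1$.

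\begin{theorem}\label{thm:main}
There is $\beta=\beta(n)\in(0,1)$ such that, for every $g\in C_c^\infty(\R^n)$ and almost every $s>0$, the following statements hold.
\begin{enumerate}
\item[(i)] We have
\[
 \dim_P\Sing\le n-1-\beta,\qquad
 \int_0^\infty\!\!\int|A|^{2+\beta}\,d\mu_t\,dt<\infty .
\]
\item[(ii)] For every $t\ge0$, the measure $\mu_t$ is finite and equals the perimeter measure of $E_t$. For almost every $t$, its generalized mean curvature is the classical vector $\vec H$ of the regular part.
\item[(iii)] Equality holds in \eqref{BI} for all $0\le t_1<t_2$ and all $\varphi\in C^1(\R^n\times[0,\infty))$. In particular,
\begin{equation}\label{EE}
 \Hm^{n-1}(\Gamma_t)+\int_0^t\!\!\int|\vec H|^2\,d\mu_\tau\,d\tau=\Hm^{n-1}(\Gamma_0)
 \qquad\text{for all }t\ge0 .
\end{equation}
\end{enumerate}
\end{theorem}

For the second result, let $r_\varepsilon$ be the standard mollification at scale $\varepsilon$ of the signed distance to $\Gamma_0$, taken positive in $E_0$.

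\begin{theorem}\label{thm:AC}
For almost every $s>0$, the solutions of \eqref{AC} with $u_\varepsilon(\cdot,0)=\tanh\bigl(r_\varepsilon/(\sqrt2\,\varepsilon)\bigr)$ satisfy
\[
 \mu^\varepsilon_t\rightharpoonup\sigma_W\,\Hm^{n-1}\llcorner\Gamma_t
 \qquad\text{as }\varepsilon\to0,\quad\text{for every }t\ge0 .
\]
\end{theorem}

These theorems settle the two questions for generic data. They do not cover every non-fattening level, and they do not exclude tangent flows of higher multiplicity at points of the small set $\Sing$. The constant $\beta$ is not optimal. The mean convex case suggests the bound $n-2$ in (i).

Theorem~\ref{thm:AC} is a parabolic counterpart of a result of Chen and Lan \cite{CL}, who extended a theorem of Guaraco, Marques and Neves \cite{GMN} to anisotropic energies. They assume nothing about the stability of the diffuse solutions. Instead, a positive eigenfunction of the Jacobi operator generates a foliation around the limit interface, comparison with this foliation confines the transition layer, and an upper bound for the energy gives multiplicity one. This suggests looking for a foliation around the flow as well. Ours consists of the neighboring level sets. The analogue of the eigenfunction is the lapse $J=1/|\nabla w|$, which solves the linearized flow.

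To make use of $J$ we compare it with the reciprocal $Z$ of the radius of the largest balls that touch a leaf from both sides. Andrews \cite{And} introduced this two-point method, and Andrews, Langford and McCoy \cite{ALM} showed that $Z$ is a subsolution of the linearized flow. A gradient term found by Brendle \cite{Bre} makes $\log(Z/J)$ a subsolution of the heat equation itself. The main new ingredient is a modification $K$ of $Z$ which cannot grow where the curvature is small compared with $K$. Using Simons' identity in integrated form, as Huisken did in \cite{Hui84}, we deduce a bound for
\[
 \iint|A|^4J^{\alpha-2}\qquad\text{with some }\alpha=\alpha(n)>0 .
\]
The gain $\alpha$ is what matters. Interpolation with the $L^1$ estimate of \cite{ES4} shows that, on almost every leaf, $J^{\alpha/3}$ is a supersolution of the heat equation with a source of finite mass. Singular points can only occur where this source concentrates. Positive Jacobi fields were used for generic flows in \cite{CCMS}, and the logarithm of the separation between sheets plays a central role in \cite{BK}.

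Section~2 introduces the smooth approximating flows. Section~3 constructs the barriers and proves the integral estimates. Section~4 bounds the singular set of a generic leaf, and Section~5 contains the proofs of the two theorems.

\section{Preliminaries}

\begin{lemma}\label{lem:relabel}
It suffices to prove Theorem~\ref{thm:main} under the additional assumption
\begin{equation}\label{prep}
 \sup_{0<\delta<1}\int_{\R^n}\Bigl|\dv\frac{\nabla g}{\sqrt{\delta^2+|\nabla g|^2}}\Bigr|\,dx<\infty .
\end{equation}
\end{lemma}

\begin{proof}
The positive regular values of $g$ form an open set of full measure in $(0,\infty)$. So we may restrict to $s\in(a,b)$, where $[a,b]\subset(0,\infty)$ consists of regular values. Choose a smooth $\zeta$ with $\zeta(0)=0$ such that $\zeta'$ is positive on $(a,b)$, vanishes elsewhere, and first increases and then decreases. Then $\zeta\circ w$ solves \eqref{LS} with data $\zeta\circ g$ \cite{CGG,ES1}, and $\zeta$ only relabels the levels in $(a,b)$, by a diffeomorphism.

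It remains to check \eqref{prep} for $\zeta\circ g$. The vector field in question is $m(r)\nabla g/|\nabla g|$, where
\[
 m(r)=\frac r{\sqrt{1+r^2}},\qquad r=\frac{\zeta'(g)|\nabla g|}\delta .
\]
On $\{a\le g\le b\}$ we have $|\nabla g|\ge c>0$. Since $m'$ is decreasing and $rm'(r)\le1$, the divergence is bounded in absolute value by
\[
 C+C\,m'\bigl(c\zeta'(g)/\delta\bigr)\,|\zeta''(g)|/\delta .
\]
By the coarea formula, the integral of the last term is at most a constant times the total variation of $m(c\zeta'/\delta)$. This variation is at most $2$.
\end{proof}

We assume \eqref{prep} from now on. Let $g$ be supported in $B_R$. By comparison, $w$ vanishes outside $B_R$, and there is $T>1$ such that $w=0$ for $t\ge T-1$. We may therefore regard $w$ as a solution on the torus $\mathbb T=\R^n/(6R\mathbb Z)^n$.

For $0<\delta<1$, let $w^\delta$ be the smooth solution on $\mathbb T\times[0,T]$ of
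\begin{equation}\label{reg}
 w^\delta_t=Q\dv\frac{\nabla w^\delta}{Q},\qquad Q=\sqrt{\delta^2+|\nabla w^\delta|^2},\qquad w^\delta(\cdot,0)=g .
\end{equation}
Then $w^\delta\to w$ uniformly as $\delta\to0$. This is the construction in \cite[\S4]{ES1}, which applies equally on the torus.

The graphs $M_t=\{(x,z):z=w^\delta(x,t)/\delta\}$ are periodic hypersurfaces of $\R^{n+1}$ moving by mean curvature. Integrals over $M_t$ are taken over one period, with respect to the area measure $d\mu$. Let
\[
 \nu=\frac{(-\nabla w^\delta,\delta)}Q,\qquad A=d\nu,\qquad H=\tr A,\qquad J=\frac{\nu_{n+1}}\delta=\frac1Q .
\]
Thus $w^\delta_t=-QH$ and
\begin{equation}\label{measure}
 \delta J\,d\mu=dx .
\end{equation}
We parametrize the flow by normal motion and put $\Box=\partial_t-\Delta_{M_t}$. The position vector is annihilated by $\Box$, and we have the standard identities \cite{Hui84}
\begin{gather}
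 \partial_t\,d\mu=-H^2d\mu,\qquad \Box\nu=|A|^2\nu,\qquad \Box A^i_j=|A|^2A^i_j,\label{evol}\\
 \Box|A|^2=2|A|^4-2|\nabla A|^2,\qquad
 \Delta A=\nabla^2H+HA^2-|A|^2A .\label{simons}
\end{gather}
In particular $\Box J=|A|^2J$, so that
\begin{equation}\label{logJ}
 \Box\log J=|A|^2+|\nabla\log J|^2 .
\end{equation}
All constants below are independent of $\delta$.

The next estimate is due to Evans and Spruck \cite{ES4}. We recall its short proof.

\begin{lemma}\label{lem:L1}
For all $t\in[0,T]$, we have $\delta\int_{M_t}|H|J\,d\mu\le C$.
\end{lemma}

\begin{proof}
By \eqref{measure}, the left side equals $\int_{\mathbb T}|H|\,dx$. At $t=0$ it is bounded by \eqref{prep}. Differentiating $H=-\dv(\nabla w^\delta/Q)$ at fixed $x$ gives
\[
 H_t=-\dv(a\nabla w^\delta_t),\qquad a=Q^{-1}\bigl(I-Q^{-2}\nabla w^\delta\otimes\nabla w^\delta\bigr)>0 .
\]
Hence $\int\eta(-w^\delta_t)H_t\,dx\le0$ for every smooth increasing odd function $\eta$. Let $\eta$ tend to the sign function. Since $-w^\delta_t$ and $H$ have the same sign, $\int|H|\,dx$ is nonincreasing.
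\end{proof}

Let $F$ and $b$ be continuous periodic functions on the flow. We say that $\Box F\le b$ \emph{in the barrier sense} if, near each point with $t>0$, there is a smooth function $\ell\le F$ such that $\ell=F$ and $\Box\ell\le b$ at that point. Such inequalities can be added.

\begin{lemma}[Comparison]\label{lem:comp}
Suppose that $\Box F\le b$ in the barrier sense.
\begin{enumerate}
\item[(i)] If $b=0$, then $F\le\max_{M_0}F$.
\item[(ii)] If $F\ge0$, then $0\le\int_{M_0}F\,d\mu+\int_0^T\!\int_{M_t}b\,d\mu\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde F$ be smooth and periodic, with $\Box\tilde F>b$ everywhere and $\tilde F>F$ at $t=0$. At a first contact point of $\tilde F$ and $F$, we would have $\Box\tilde F\le\Box\ell\le b$. Hence $\tilde F>F$.

For (i), take $\tilde F=\max_{M_0}F+\eta(1+t)$ and let $\eta\downarrow0$. For (ii), solve $\Box\tilde F=\tilde b$ with smooth data that approximate $b$ and $F|_{t=0}$ uniformly from above. Then $\tilde F>0$, so $\frac d{dt}\int\tilde F\,d\mu\le\int\tilde b\,d\mu$. Integrate and pass to the limit.
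\end{proof}

\section{Positive Jacobi fields and two-point barriers}

Fix a smooth function $\psi$ on $[0,\pi/2)$ such that
\[
 0\le\psi(\theta)\le\theta,\quad 0\le\psi'\le3,\quad
 \psi=0\ \text{ on }[0,\tfrac1{20}],\quad\psi(\theta)=\theta\ \text{ for }\theta\ge\tfrac1{10}.
\]
Define $G$ on $[0,\pi/2]$ by
\[
 G(\theta)=\cos\theta\quad\text{for }\theta\ge\tfrac1{10},\qquad (\log G)'=-\tan\psi .
\]
Then $G$ is constant on $[0,\frac1{20}]$, and $\frac12\cos\theta\le G(\theta)\le\cos\theta$.

For distinct points $p,q\in M_t\subset\R^{n+1}$, let $d=|p-q|$, and let $\theta\in[0,\pi/2]$ be the angle between $p-q$ and the normal line at $p$. Set
\begin{equation}\label{ZK}
 Z(p)=\max\Bigl\{1,\ \sup_{q\ne p}\frac{2\cos\theta}d\Bigr\},\qquad
 K(p)=\max\Bigl\{1,\ \sup_{q\ne p}\frac{2G(\theta)}d\Bigr\}.
\end{equation}
Both quotients tend to zero as $d\to\infty$. Near the diagonal they coincide. They extend continuously when the diagonal is replaced by the unit tangent bundle, with value $|A(e,e)|$ at the direction $e$. Hence $Z$ and $K$ are continuous and periodic, and
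\begin{equation}\label{order}
 \|A\|\le K\le Z\le2K ,
\end{equation}
where $\|A\|$ is the largest absolute value of a principal curvature. The two open balls of radius $1/Z(p)$ that are tangent to $M_t$ at $p$ do not meet $M_t$.

\begin{lemma}\label{lem:barrier}
There is $C_1=C_1(n)$ such that, in the barrier sense,
\begin{equation}\label{barrier}
 \Box\log Z\le|A|^2,\qquad \Box\log K\le C_1\frac{|A|^4}{K^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ stand for $Z$ or $K$, and fix a point $(p_0,t_0)$. Unless stated otherwise, all quantities are evaluated there. If $Y=1$, take $\ell=0$. So assume $Y>1$. We are free to reverse the sign of $\nu$.

\medskip
\emph{Case 1: $Y=\|A\|$.} We may assume that $Ae_1=Ye_1$, where $e_1,\dots,e_n$ is an orthonormal basis of $T_{p_0}M_{t_0}$. When $q$ moves with signed arc length $r$ along the geodesic in the direction $e_1$, both quotients in \eqref{ZK} equal
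\[
 Y+\tfrac13r\,\nabla_1A_{11}+O(r^2).
\]
They are at most $Y$, so $\nabla_1A_{11}=0$. Therefore $\zeta=(2Y)^{-1}\sum_i(\nabla_iA_{11})e_i$ is orthogonal to $e_1$.

Choose a time-independent vector field $V$ with $V=e_1$, $\nabla_1V=\zeta$ and $\nabla_iV=0$ for $i\ge2$ at the point. Let $m=A(V,V)/|V|^2$. By \eqref{order}, $\ell=\log m$ lies below $\log Y$ nearby and agrees with it at the point. We have $\nabla m=2Y\zeta$ and, by \eqref{evol}, $\partial_tm=(\Delta A)_{11}+|A|^2Y$. The Codazzi equation and the bound $A\ge-YI$ give
\begin{align*}
 \Delta m&=(\Delta A)_{11}+4\nabla_1A(e_1,\zeta)+2\bigl(A(\zeta,\zeta)-Y|\zeta|^2\bigr)\\
 &\ge(\Delta A)_{11}+8Y|\zeta|^2-4Y|\zeta|^2=(\Delta A)_{11}+|\nabla m|^2/Y .
\end{align*}
Hence $\Box\ell=\Box m/m+|\nabla m|^2/m^2\le|A|^2$. Since $Y\le|A|$, we also have $\Box\ell\le|A|^4/Y^2$.

\medskip
In the remaining cases $Y>\|A\|$, and the supremum is attained at some $q_0\ne p_0$. We orient $\nu$ so that $\langle p_0-q_0,\nu\rangle>0$. Write the logarithm of the relevant quotient as a smooth function $k(X,\nu)$ of $X=p-q$ and $\nu=\nu(p)$. The maximality of $q_0$ gives
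\begin{equation}\label{first}
 T_{q_0}M_{t_0}=(\nabla_Xk)^\perp .
\end{equation}
Given orthonormal bases $e_i$ at $p_0$ and $e_i'$ at $q_0$, let $p\mapsto q(p)$ be the time-independent map that identifies the corresponding normal coordinates of $M_{t_0}$. Put
\[
 \ell(p,t)=k\bigl(p-q(p),\nu(p)\bigr).
\]
Then $\ell\le\log Y$ nearby, with equality at the point. There we have
\begin{equation}\label{chain}
 \Box X=0,\qquad\nabla_iX=v_i:=e_i-e_i',\qquad\Box\nu=|A|^2\nu,\qquad\nabla_i\nu=Ae_i .
\end{equation}
Let $\xi=X/d$, and let $\xi^\top$ be its projection to $T_{p_0}M_{t_0}$, so that $|\xi^\top|=\sin\theta$.

\medskip
\emph{Case 2: $Y=Z$, or $Y=K$ and $\theta\ge\frac1{10}$.} Here $k=\log(2h)-\log d^2$ with $h=\langle X,\nu\rangle$, at least to second order at the point. By \eqref{first}, the tangent plane at $q_0$ is the reflection of the one at $p_0$ across $\xi^\perp$. We take $e_i'$ to be the reflection of $e_i$, so that $v_i=2\langle e_i,\xi\rangle\xi$. Then \eqref{chain} gives
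\begin{align*}
 \Box h&=|A|^2h-4A(\xi^\top,\xi^\top),&\nabla h&=\frac{2h}d\,\xi^\top+d\,A\xi^\top,\\
 \Box d^2&=-8|\xi^\top|^2,&\nabla d^2&=4d\,\xi^\top .
\end{align*}
Since $Y=2h/d^2=2\cos\theta/d$, we obtain
\begin{equation}\label{case2}
 \Box\ell=|A|^2-\frac{4|\xi^\top|^2}{d^2}+\frac{d^2|A\xi^\top|^2}{h^2}
 \le|A|^2-\tan^2\theta\,\bigl(Y^2-\|A\|^2\bigr).
\end{equation}
This is at most $|A|^2$, which completes the proof for $Z$.

Let $Y=K$ and $\theta\ge\frac1{10}$. For a small constant $c>0$, the right side of \eqref{case2} is negative when $|A|\le cK$. When $|A|>cK$, it is at most $|A|^2\le c^{-2}|A|^4/K^2$.

\medskip
\emph{Case 3: $Y=K$ and $\theta<\frac1{10}$.} Now $k=\log(2G(\theta))-\log d$, and $1/d$ is comparable with $K$. If $\theta<\frac1{20}$, then $k$ does not depend on $\nu$. Otherwise $|k_\nu|+|k_{\nu\nu}|+d\,|k_{X\nu}|\le C$. The chain rule and \eqref{chain} therefore give
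\begin{equation}\label{case3}
 \Box\ell\le-\sum_ik_{XX}[v_i,v_i]+C\,\mathbf 1_{\{\theta\ge1/20\}}\bigl(|A|^2+|A|K\bigr).
\end{equation}

Choose $e_1$ so that $\xi=\cos\theta\,\nu+\sin\theta\,e_1$, and let $\eta=-\sin\theta\,\nu+\cos\theta\,e_1$. In the polar frame $(\xi,\eta)$ of the plane spanned by $\nu$ and $e_1$,
\[
 \nabla_Xk=-\frac{\xi+\tan\psi\,\eta}d,\qquad
 k_{XX}=\frac1{d^2}\begin{pmatrix}1&\tan\psi\\ \tan\psi&-1-\psi'\sec^2\psi\end{pmatrix}.
\]
By \eqref{first}, we may take $e_1'=-\sin\psi\,\xi+\cos\psi\,\eta$ and $e_i'=e_i$ for $i\ge2$. Since $e_1=\sin\theta\,\xi+\cos\theta\,\eta$, we get $v_i=0$ for $i\ge2$ and
\[
 v_1=(\sin\theta+\sin\psi)(\xi-\tau\eta),\qquad\tau=\tan\frac{\theta-\psi}2 .
\]
As $0\le\psi\le\theta<\frac1{10}$ and $0\le\psi'\le3$, it follows that
\[
 k_{XX}[v_1,v_1]=\frac{(\sin\theta+\sin\psi)^2}{d^2}\Bigl(1-2\tau\tan\psi-(1+\psi'\sec^2\psi)\tau^2\Bigr)
 \ge\frac{\sin^2\theta}{2d^2}.
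\]
Thus \eqref{case3} gives $\Box\ell\le0$ if $\theta<\frac1{20}$, and also if $|A|\le cK$ for a small $c=c(n)>0$. In all other cases it gives $\Box\ell\le C|A|^4/K^2$.
\end{proof}

We first compare $Z$ with the lapse of the foliation.

\begin{lemma}\label{lem:ZJ}
There is $C_0=C_0(g)$ such that $1\le Z\le C_0J$ on $M_t$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $p,q\in M_0$ lie over $x,y\in\R^n$. Then
\[
 |\langle q-p,\nu(p)\rangle|=J(p)\,|g(y)-g(x)-\nabla g(x)\cdot(y-x)|\le\tfrac12\|D^2g\|_\infty J(p)\,|p-q|^2 .
\]
Moreover $1/J\le1+\|\nabla g\|_\infty$ on $M_0$. So the claim holds at $t=0$. By \eqref{logJ} and \eqref{barrier},
\begin{equation}\label{ratio}
 \Box\log(Z/J)\le-|\nabla\log J|^2\le0
\end{equation}
in the barrier sense, and Lemma~\ref{lem:comp}(i) applies.
\end{proof}

The following weighted estimate is the central step of the paper.

\begin{proposition}\label{prop:key}
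There are $\alpha\in(0,1)$ and $C$, depending only on $n$, such that
\begin{equation}\label{key}
 \int_0^T\!\!\int_{M_t}|A|^4J^{\alpha-2}\,d\mu\,dt\le C\int_{M_0}Z^2J^{\alpha-2}\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
Let $0<\alpha<1$. In this proof, constants depend only on $n$ and not on $\alpha$. Set
\[
 \omega=J^{\alpha-2},\qquad B=\nabla\log J,\qquad f=K^\alpha(Z/J)^{2-\alpha}.
\]
By \eqref{order},
\[
 \frac1{2n}|A|^2\omega\le f\le Z^2\omega\le4K^2\omega .
\]
We combine \eqref{barrier} and \eqref{ratio}, and use $\Box e^\ell\le e^\ell\,\Box\ell$. In the barrier sense,
\[
 \Box f\le f\Bigl(C_1\alpha\frac{|A|^4}{K^2}-|B|^2\Bigr)
 \le\omega\Bigl(4C_1\alpha|A|^4-\frac1{2n}|A|^2|B|^2\Bigr).
\]
Hence Lemma~\ref{lem:comp}(ii) gives
\begin{equation}\label{k1}
 \iint\omega|A|^2|B|^2\le2n\int_{M_0}Z^2\omega+8nC_1\alpha\iint\omega|A|^4 .
\end{equation}

Next, \eqref{logJ} implies $\Box\omega\le(\alpha-2)|A|^2\omega$, and $|\nabla\omega|\le2|B|\omega$. By \eqref{simons},
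\begin{align*}
 \Box(|A|^2\omega)&\le\omega\bigl(\alpha|A|^4-2|\nabla A|^2+8|A||\nabla A||B|\bigr)\\
 &\le\omega\bigl(\alpha|A|^4-|\nabla A|^2+16|A|^2|B|^2\bigr).
\end{align*}
We integrate this, keeping the term that comes from $\partial_t\,d\mu=-H^2d\mu$, and add $17$ times \eqref{k1}. The result is
\begin{equation}\label{k2}
 \iint\omega\bigl(|\nabla A|^2+|A|^2|B|^2+H^2|A|^2\bigr)\le C\int_{M_0}Z^2\omega+C_2\alpha\iint\omega|A|^4 .
\end{equation}

Finally, pair Simons' identity in \eqref{simons} with $\omega A$ and integrate by parts on $M_t$:
\begin{align*}
 \int\omega|A|^4&=\int\omega\bigl(\langle A,\nabla^2H-\Delta A\rangle+H\tr A^3\bigr)\\
 &\le C\int\omega\bigl(|\nabla A|^2+|A||\nabla A||B|+|H||A|^3\bigr).
\end{align*}
By Young's inequality,
\begin{equation}\label{k3}
 \int\omega|A|^4\le C_3\int\omega\bigl(|\nabla A|^2+|A|^2|B|^2+H^2|A|^2\bigr).
\end{equation}
All these integrals are finite, because the flow is smooth and periodic. Choose $\alpha$ with $C_2C_3\alpha\le\frac12$. Then \eqref{k2} and \eqref{k3} give \eqref{key}.
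\end{proof}

From now on, we set
\[
 \beta=\alpha/3,\qquad F=J^\beta .
\]
By \eqref{logJ},
\begin{equation}\label{boxF}
 \Box F=F\bigl(\beta|A|^2+\beta(1-\beta)|\nabla\log J|^2\bigr)\ge0 .
\end{equation}
Together with Lemma~\ref{lem:ZJ}, this implies
\begin{equation}\label{dominate}
 1\le Z^\beta\le CF,\qquad|A|^{2+\beta}\le C\,\Box F,\qquad|\nabla F|\le F+C\,\Box F .
\end{equation}

\begin{proposition}\label{prop:mass}
There is a constant $C$, independent of $\delta$, such that
\[
 \delta\int_0^T\!\!\int_{M_t}(F+\Box F)\,d\mu\,dt\le C .
\]
\end{proposition}

\begin{proof}
By \eqref{measure} and the bound $J\ge1/C_0$, we have
\begin{equation}\label{subunit}
 \delta\int_{M_t}J^\gamma\,d\mu=\int_{\mathbb T}J^{\gamma-1}\,dx\le C\qquad\text{for }0\le\gamma\le1 .
\end{equation}
This bounds the integral of $F$. Since $Z^2J^{\alpha-2}\le C_0^2J^\alpha$, it also shows, by \eqref{key}, that $\delta\iint|A|^4J^{\alpha-2}\le C$. Now observe that
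\[
 H^2F=\bigl(H^4J^{\alpha-2}\bigr)^{1/3}\bigl(|H|J\bigr)^{2/3}.
\]
H\"older's inequality and Lemma~\ref{lem:L1} give $\delta\iint H^2F\le C$. Therefore, using \eqref{subunit} once more,
\[
 \delta\iint\Box F=\delta\int_{M_T}F-\delta\int_{M_0}F+\delta\iint H^2F\le C .\qedhere
\]
\end{proof}

\section{Flatness and regularity of generic leaves}

We begin with a rigidity statement for hypersurfaces that are touched by large balls at most of their points.

\begin{lemma}\label{lem:flat}
Let $N_k=\partial U_k$ be smooth boundaries in $\R^{n+1}$ with locally uniformly bounded area. Let $Z_k>0$ be continuous functions on $N_k$ such that the two open balls of radius $1/Z_k(p)$ tangent at $p$ do not meet $N_k$. Assume that
\[
 \int_{N_k\cap B_L}Z_k^\beta\,d\Hm^n\to0\qquad\text{for every }L>0 .
\]
Then a subsequence of $\Hm^n\llcorner N_k$ converges either to zero or to the area measure of a hyperplane with multiplicity one.
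\end{lemma}

\begin{proof}
Choose $r_k\to\infty$ so slowly that the sets $N_k'=\{Z_k\le1/r_k\}$ satisfy $\Hm^n((N_k\setminus N_k')\cap B_L)\to0$ for every $L$. If $N_k'$ leaves every compact set, the limit is zero. Otherwise, along a subsequence, there are $p_k\in N_k'$ such that $p_k$ converges and the outer normals $\nu(p_k)$ converge to some $\nu_0$. The two balls of radius $r_k$ at $p_k$ force $U_k$ to converge in $L^1_{\rm loc}$ to a half-space with outer normal $\nu_0$. Call its boundary $\Pi$.

Let $p,q\in N_k'$. The inner ball at either point is disjoint from the outer ball at the other, so
\[
 \bigl|p-q\pm r_k(\nu(p)+\nu(q))\bigr|\ge2r_k .
\]
Adding the squares gives $|\nu(p)-\nu(q)|\le|p-q|/r_k$. Thus $\nu\to\nu_0$ locally uniformly on $N_k'$. For $\varphi\in C_c^1(\R^{n+1})$, we conclude that
\[
 \int_{N_k}\varphi=\int_{N_k}\varphi\,\nu\cdot\nu_0+o(1)=\int_{U_k}\nu_0\cdot\nabla\varphi+o(1)\longrightarrow\int_\Pi\varphi .\qedhere
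\]
\end{proof}

We now select the levels. The vertical translates
\[
 M^{\delta,s}_t=M_t-\frac s\delta\,e_{n+1}=\{(x,z):w^\delta(x,t)-\delta z=s\}
\]
foliate $\R^{n+1}$, and we regard $Z$ and $F$ as functions on each of them. Let $\Omega=B_{2R}\times(-1,1)$. A given point of $M_t$ is moved into $\{|z|<1\}$ for an interval of values of $s$ of length $2\delta$. Hence Proposition~\ref{prop:mass} gives
\[
 \int_0^\infty\Bigl(\int_0^T\!\!\int_{M^{\delta,s}_t\cap\Omega}(F+\Box F)\,d\mu\,dt\Bigr)ds\le C .
\]
Call $s>0$ \emph{good} if the following three conditions hold.
\begin{enumerate}
\item[(a)] The level $s$ is a regular value of $g$.
\item[(b)] The level $s$ is not a local maximum or minimum value of $w$ in $\R^n\times(0,\infty)$.
\item[(c)] The expression in parentheses above is bounded along some sequence $\delta_j\to0$.
\end{enumerate}
Condition (b) fails for at most countably many $s$, because each such value is the maximum or minimum of $w$ on a rational ball. By Sard's theorem and Fatou's lemma, almost every $s$ is good.

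Fix a good $s$. Let $M^j_t=M_t^{\delta_j,s}$, with area measure $\mu^j_t$. Constants may now depend on $s$, but not on $j$. We have
\begin{equation}\label{good}
 \int_0^T\!\!\int_\Omega(F+\Box F)\,d\mu^j_t\,dt\le C .
\end{equation}
For $\chi\in C_c^1(\Omega)$, the flow satisfies $\frac d{dt}\int\chi^2d\mu^j_t\le\int|\nabla\chi|^2d\mu^j_t$. Since $F\ge1/C$, the areas are therefore uniformly bounded on compact subsets of $\Omega\times(0,T)$. Huisken's monotonicity formula \cite{Hui90}, with a cutoff, then gives
\begin{equation}\label{area}
 \mu^j_t(B_r(p))\le Cr^n
\end{equation}
for $(p,t)$ in any such compact set and all small $r$.

By the compactness theorem for Brakke flows \cite[\S7]{Ilm94}, we may assume that $\mu^j_t\rightharpoonup\bar\mu_t$ in $\Omega$ for every $t\in(0,T)$, where $\bar\mu_t$ is a Brakke flow. We may also assume that the measures $\Box F\,d\mu^j_t\,dt$ converge to a finite measure $\lambda$ on $\Omega\times(0,T)$.

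We use White's local regularity theorem \cite{W05} in the following form. \emph{Suppose that smooth flows converge as Brakke flows, and that the Gaussian density of the limit at a point is at most one. Then, in a space-time neighborhood of this point, the flows are either eventually empty or converge smoothly with multiplicity one.} Let $S\subset\Omega\times(0,T)$ be the relatively closed set of points at which this conclusion fails for $M^j_t$.

\begin{proposition}\label{prop:reg}
We have $\dim_PS\le n-\beta$. Outside $S$, the smooth limit of $M^j_t$ is $\Gamma_t\times(-1,1)$.
\end{proposition}

\begin{proof}
Let $P_r$ denote the parabolic ball of radius $r$ about a point $(p_0,t_0)\in\Omega\times(0,T)$. We claim that $(p_0,t_0)\notin S$ whenever
\begin{equation}\label{small}
 \lambda(P_r)=o(r^{n-\beta})\qquad\text{as }r\to0 .
\end{equation}
By the Vitali covering lemma, the set where $\limsup_{r\to0}r^{\beta-n}\lambda(P_r)>1/k$ has finite $(n-\beta)$-dimensional parabolic measure for every $k$. So the claim gives the dimension bound.

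Assume \eqref{small}. Let
\[
 \rho(p,t)=(4\pi(t_0-t))^{-n/2}\exp\Bigl(-\frac{|p-p_0|^2}{4(t_0-t)}\Bigr),
\]
and let $\chi\in C_c^\infty(\Omega)$ be a nonnegative cutoff with small support, equal to $1$ near $p_0$. The kernel $\rho$ is bounded on the support of $\nabla\chi$, and $|\Box\chi|\le C$. The weighted monotonicity formula and \eqref{dominate} give
\begin{align*}
 \frac d{dt}\int F\chi\rho\,d\mu^j_t&\le\int\rho\,\bigl(\chi\,\Box F+F\,\Box\chi-2\nabla F\cdot\nabla\chi\bigr)\,d\mu^j_t\\
 &\le\int\chi\rho\,\Box F\,d\mu^j_t+C\int_\Omega(F+\Box F)\,d\mu^j_t .
\end{align*}
By \eqref{good}, there is a time in $(t_0/2,3t_0/4)$ at which $\int_\Omega F\,d\mu^j_t\le C$. We integrate from this time to $t_0-r^2$. Since $\rho$ is at most a constant times the parabolic distance to $(p_0,t_0)$ raised to the power $-n$, we obtain from \eqref{small}
\[
 \limsup_{j\to\infty}\int F\chi\rho\,d\mu^j_{t_0-r^2}
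 \le C+C\sum_{i\ge0}(2^ir)^{-n}\lambda(P_{2^{i+1}r})=o(r^{-\beta}).
\]
By \eqref{dominate}, this implies
\begin{equation}\label{Zsmall}
 \lim_{r\to0}\ \limsup_{j\to\infty}\int(rZ)^\beta\chi\rho\,d\mu^j_{t_0-r^2}=0 .
\end{equation}

The Gaussian density of $\bar\mu$ at $(p_0,t_0)$ is
\[
 \Theta=\lim_{r\to0}\lim_{j\to\infty}\int\chi\rho\,d\mu^j_{t_0-r^2}.
\]
Choose $r_k\to0$ and $j_k\to\infty$ along which both this limit and the limit in \eqref{Zsmall} are realized. By \eqref{area} and \eqref{Zsmall}, Lemma~\ref{lem:flat} applies to
\[
 N_k=r_k^{-1}\bigl(M^{j_k}_{t_0-r_k^2}-p_0\bigr),\qquad Z_k=r_kZ .
\]
The Gaussian area of a hyperplane is at most one, and \eqref{area} controls the tails of the Gaussian. Hence $\Theta\le1$, and White's theorem proves the claim.

It remains to identify the limit. Since $w^\delta\to w$ uniformly, every limit point $(x,z,t)$ of the flows $M^j$ satisfies $w(x,t)=s$. Conversely, let $w(x,t)=s$ and $|z|<1$. By (b), the function $w-s$ takes both signs in every space-time neighborhood of $(x,t)$. So every neighborhood of $(x,z,t)$ meets $M^j$ for all large $j$. This proves the second assertion.
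\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:AC}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be good. By (a), the flow $\Gamma_t$ is classical for a short time \cite[\S6]{ES1}. It is contained in $B_R$, and it is empty for $t\ge T-1$. So we only need to consider times in $(0,T)$.

\medskip
\emph{Step 1: the singular set.} Let $\Sigma$ be the set of $(x,t)$ such that $(x,z,t)\in S$ for all $z\in(-1,1)$. The coarea inequality \cite[2.10.25]{Fed} for the function $z$, together with Proposition~\ref{prop:reg}, gives
\[
 \dim_P\Sigma\le n-1-\beta .
\]
Near a point of the flow outside $\Sigma$, the product $\Gamma_t\times\R$ is a smooth flow at some height $z$. Hence $\Gamma_t$ is a smooth flow there, and $\Sing\subset\Sigma$. By \eqref{dominate} and \eqref{good},
\begin{equation}\label{Lp}
 \int_0^T\!\!\int_\Omega|A|^{2+\beta}\,d\mu^j_t\,dt\le C .
\end{equation}
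Smooth convergence outside $S$ and Fatou's lemma now give (i).

\medskip
\emph{Step 2: convergence of the measures.} Every time slice of $S$ has zero $\Hm^n$ measure. By \eqref{area}, it also has zero $\bar\mu_t$ measure. Hence
\begin{equation}\label{conv}
 \mu^j_t\rightharpoonup\bar\mu_t=\mu_t\otimes dz\quad\text{in }\Omega,\qquad\text{for every }t\in(0,T).
\end{equation}
In particular $\mu_t$ is finite.

The hypersurface $M^j_t$ bounds the set $\{w^{\delta_j}-\delta_jz>s\}$, and it converges with multiplicity one outside $S$. Thus, near each point of $\Gamma_t$ outside $\Sigma$, we have $w>s$ on one side of $\Gamma_t$ and $w<s$ on the other. Since $\partial E_t\subset\Gamma_t$ and the time slices of $\Sigma$ are $\Hm^{n-1}$-null, $\mu_t$ is the perimeter measure of $E_t$.

\medskip
\emph{Step 3: convergence of the curvature terms.} Let $\mathcal K\subset\Omega\times(0,T)$ be compact, and let $\eta>0$. The set $S\cap\mathcal K$ is null for $\bar\mu_t\,dt$. By \eqref{conv} and \eqref{area}, it has a neighborhood $\mathcal U$ whose $\mu^j_t\,dt$ measure is less than $\eta$ for all large $j$. H\"older's inequality and \eqref{Lp} give
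\[
 \iint_{\mathcal U}\bigl(1+|\vec H|^2\bigr)\,d\mu^j_t\,dt\le\eta+C\eta^{\beta/(2+\beta)} .
\]
On $\mathcal K\setminus\mathcal U$ the convergence is smooth. Letting $\eta\to0$, we see that we may pass to the limit in the space-time integral of any compactly supported continuous function of the point, the tangent plane and $\vec H$ that grows at most quadratically in $\vec H$.

We apply this first to the identity
\[
 \iint\dv_{M^j_t}V\,d\mu^j_t\,dt=-\iint\vec H\cdot V\,d\mu^j_t\,dt .
\]
Take $V=\chi(z)V_0(x,t)$, where $V_0$ is horizontal, $\chi\in C_c^\infty(-1,1)$ and $\int\chi\,dz=1$. In the limit, and using a countable dense family of fields, we find that $\vec H$ is the generalized mean curvature of $\mu_t$ for almost every $t$. This completes (ii).

Next, the smooth flows $M^j_t$ satisfy \eqref{BI} with equality for the test function $\chi(z)\varphi(x,t)$, where $\varphi$ is cut off outside a neighborhood of $\overline{B_R}$. For $0<t_1<t_2<T$, the left side converges by \eqref{conv}. The right side converges by the preceding paragraph, and the limiting vector $\vec H$ is horizontal. This gives the equality for $\mu_t$. It extends to $t_1=0$ because the flow is classical for small times. Thus (iii) holds, and the choice $\varphi=1$ gives \eqref{EE}.
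\end{proof}

We can now bound the energy of the Allen-Cahn solutions from above.

\begin{proof}[Proof of Theorem~\ref{thm:AC}]
Let $s$ be a regular value of $g$ for which Theorem~\ref{thm:main} holds. We use two known results.

First, the initial data satisfy the hypotheses of Ilmanen \cite{Ilm93}. Hence every sequence $\varepsilon\to0$ has a subsequence along which $\sigma_W^{-1}\mu^\varepsilon_t\rightharpoonup\tilde\mu_t$ for all $t\ge0$. The limit is a Brakke flow with $\tilde\mu_0=\mu_0$. It is rectifiable for almost every $t$, and it is supported in the level set flow $\Gamma_t$.

Second, by \cite{ESS}, $u_\varepsilon\to\pm1$ locally uniformly in $\{\pm(w-s)>0\}$. The result there is stated for the unmollified distance. It applies here by comparison, because for small $\varepsilon$ our data lie between the corresponding data for any two fixed regular levels $s'<s<s''$ close to $s$.

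Since $\Gamma_t$ has zero Lebesgue measure, $u_\varepsilon(\cdot,t)\to2\cdot\mathbf 1_{E_t}-1$ in $L^1_{\rm loc}$ for every $t$. The Modica-Mortola lower bound \cite{Mod} and Theorem~\ref{thm:main}(ii) give
\begin{equation}\label{lower}
 \tilde\mu_t\ge\mu_t\qquad\text{for every }t\ge0 .
\end{equation}

Fix a time at which $\tilde\mu_t$ is rectifiable and has a generalized mean curvature $\tilde H\in L^2$. Almost every time has this property. Near a regular point, $\tilde\mu_t$ is supported on the smooth hypersurface $\Gamma_t$, so its tangent planes are those of $\Gamma_t$. Test its first variation with $\varphi\nu$, where $\nu$ is a smooth extension of the unit normal of $\Gamma_t$ and $\varphi$ is supported near that point. This gives
\[
 -\int\varphi\,\tilde H\cdot\nu\,d\tilde\mu_t=\int\dv_{\Gamma_t}(\varphi\nu)\,d\tilde\mu_t=-\int\varphi\,\vec H\cdot\nu\,d\tilde\mu_t .
\]
Hence $|\tilde H|\ge|\vec H|$ holds $\tilde\mu_t$-almost everywhere on the regular part. Brakke's inequality for $\tilde\mu$, together with \eqref{lower} and \eqref{EE}, now yields
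\[
 \tilde\mu_t(\R^n)\le\mu_0(\R^n)-\int_0^t\!\!\int|\tilde H|^2d\tilde\mu_\tau\,d\tau
 \le\mu_0(\R^n)-\int_0^t\!\!\int|\vec H|^2d\mu_\tau\,d\tau=\mu_t(\R^n).
\]
In view of \eqref{lower}, this forces $\tilde\mu_t=\mu_t$ for every $t\ge0$. The limit does not depend on the subsequence, so the whole family converges.
\end{proof}

\end{document}
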